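# Halfway to the honeycomb: Dirichlet partitions without convexity, and Pleijel's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hexagonal conjecture predicts that the normalized energy of a large spectral minimal partition tends to 18.590…. For cells of arbitrary shape, the known lower bound is essentially the Faber–Krahn value 18.168…. We prove the bound 18.38, which halves the gap. This lowers Pleijel's nodal domain constant from 0.6916… to below 0.6837. We also prove an exact honeycomb theorem for the harmonic radius. No convexity, regularity or topological assumption is made on the cells.

## 1. Introduction

Let $\lambda(\Omega)$ be the first Dirichlet eigenvalue of $\Omega\subset\mathbb R^2$, and put $\Lambda=j_{0,1}^2=5.78318\ldots$. Let $S_k(D)$ be the infimum of $\sum\lambda(\Omega_i)$ over $k$ disjoint nonempty open subsets of $D$. For every bounded domain with $|\partial D|=0$,
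$$\lim_{k\to\infty}\frac{|D|\,S_k(D)}{k^2}=c_*:=\inf_k\frac{S_k((0,1)^2)}{k^2}.\tag{1}$$
See Geng–Lin [GL] for smooth domains and Cen [Ce, Theorem 1.1 and §2] in general.

Caffarelli and Lin [CL] conjectured that $c_*=\lambda(H)=18.590\ldots$, where $H$ is the regular hexagon of unit area. The analogous conjecture for the largest eigenvalue of the cells is attributed to van den Berg [HHT].

**Previous results.**

- Bucur and Fragalà [BF], motivated by these conjectures, proved the analogue for the largest Cheeger constant.
- For convex cells, [BFVV] reduced the Dirichlet problem to inequalities for polygons. Wang [Wa] and Li [Li] recently proved the polygonal Faber–Krahn inequality, and Li deduced the hexagonal bound for convex polygonal cells.
- For arbitrary cells, Faber–Krahn gives $c_*\ge\pi\Lambda=18.168\ldots$. This yields Pleijel's constant $4/\Lambda=0.69166\ldots$ [Pl]. To my knowledge, the only improvements come from the arguments of Bourgain [Bo] and Steinerberger [St], and they are minute; see [HH]. Bourgain gains about $3\cdot10^{-9}$ in Pleijel's constant.

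**Theorem 1.** *If $\Omega_1,\dots,\Omega_k$ are disjoint nonempty open subsets of a square $Q$, then*
$$\frac1k\sum_{i=1}^k\lambda(\Omega_i)\ \ge\ 18.38\,\frac{k}{|Q|}.$$
*Hence $c_*\ge18.38$, and the same asymptotic bound holds for the largest eigenvalue of the cells.*

**Corollary 2.** *Let $D$ be a bounded planar domain with $|\partial D|=0$, and let $\nu_n$ be the number of nodal domains of an $n$-th Dirichlet eigenfunction. Then*
$$\limsup_{n\to\infty}\nu_n/n\le 4\pi/18.38<0.6837 .$$

Indeed $S_{\nu_n}(D)\le\nu_n\lambda_n$, so (1) and Weyl's law apply.

Theorem 1 does not settle the hexagonal conjecture. For a related functional of the Dirichlet Laplacian we obtain the exact answer. The *harmonic radius* $r(\Omega,p)$ is defined by the expansion $\log(r/|x-p|)+o(1)$ of the Green function at its pole $p$.

**Theorem 3.** *Let $\Omega_1,\dots,\Omega_k$ be bounded domains whose translates by a lattice of covolume $A$ are pairwise disjoint, and let $p_i\in\Omega_i$. Then*
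$$\Big(\prod_{i=1}^k r(\Omega_i,p_i)\Big)^{2/k}\le r(H,0)^2\,\frac Ak ,$$
*where $H$ is centred at $0$. The honeycomb gives equality.*

**Method.** We first prove a packing inequality for condensers (§2). Given any packing, we move the interfaces, essentially without loss of modulus, until the harmonic fluxes on their two sides are proportional. In flux coordinates the area deficit of a cell is the quadratic form from Hurwitz's proof of the isoperimetric inequality. We test it against edge terms that cancel between neighbours, an idea taken from Hales [Ha]. In §3 we extract condensers from the level sets of an eigenfunction. Section 4 is independent and proves Theorem 3.

## 2. A packing inequality for condensers

A *condenser* $(E,\Omega)$ consists of an open set $\Omega$ and a connected open set $E$ with compact closure in $\Omega$. Its *modulus* is $2\pi/\operatorname{cap}(\overline E,\Omega)$. For $0<\tau\le\sigma\le\frac15$ put
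$$\phi_\sigma(V)=V+\sigma\big[0.0814+0.15(\sqrt V-1)-2.5(\sqrt V-1)^2\big],$$
$$\psi_{\sigma,\tau}(V)=\Big(1-\frac\tau2\Big)V-\frac\sigma4-0.225\,\frac{\sigma^2}{\tau}.$$
Both functions increase with $V$.

**Theorem 4.** *Fix $0<\sigma\le\frac15$. Let $(E_i,\Omega_i)$, $1\le i\le k$, be condensers with disjoint $\Omega_i$ in a square $Q$. Suppose that their moduli are at least $\tau_i\in(0,\sigma]$, and that*
$$V_i:=e^{2\tau_i}|E_i|/\pi>1/3 .$$
*Label each condenser "full" or "thin", where "full" requires $\tau_i=\sigma$. Give it the value $\phi_\sigma(V_i)$ or $\psi_{\sigma,\tau_i}(V_i)$, respectively. Then the sum of the values is at most $|Q|/\pi$.*

Carleman's inequality gives only $\sum V_i\le|Q|/\pi$. The gain is the term $0.0814\sigma$.

We make three reductions.

1. A bounded domain contains smooth closed topological disks of almost full area. After multiplying $\sigma$ and all $\tau_i$ by a factor slightly below $1$, we may therefore assume that the $E_i$ are such disks and that the moduli exceed $\tau_i$.
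2. Choose a smooth Jordan domain $Q'\supset\overline Q$, and let $E_0$ be its complement in the Riemann sphere. Put $\Omega_0=\widehat{\mathbb C}\setminus\overline Q$. Fix $\tau_0>0$ smaller than $\sigma$, than $0.1$, and than the modulus of $(E_0,\Omega_0)$. Label this condenser thin.
3. It suffices to bound the sum of the values by $|Q'|/\pi+C(\tau_0)$ for $k\ge2$. Indeed, apply that bound to $N^2$ copies of the configuration in $NQ$, let $N\to\infty$, and then shrink $Q'$ to $Q$.

### 2.1. Matching the fluxes

**Lemma 5.** *There are continuous functions $t_0,\dots,t_k\ge0$ on the sphere with disjoint connected positivity sets $C_i\supset E_i$, called cells, such that:*

**(a)** *$t_i$ equals a constant larger than $\tau_i$ on $E_i$, and is harmonic with total flux $2\pi$ in $C_i\setminus E_i$.*

**(b)** *Up to finitely many curves, $\Sigma=\widehat{\mathbb C}\setminus\bigcup E_i$ is a union of $N$ strips. Each strip is foliated by gradient lines which descend from some $\partial E_i$ to a common boundary arc of $C_i$ and $C_j$, and then ascend to $\partial E_j$. On that arc $|\nabla t_i|/|\nabla t_j|$ is constant.*

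**(c)** *$N\le3k-k'$, where $k'$ is the number of $t_i$ having a critical point in $C_i\setminus E_i$.*

**(d)** *For $i\ge1$ and a regular value $t>0$, each hole of $\{t_i>t\}$ contains a cell $C_j$ with $j\ge1$.*

*Proof.* For weights $w_i>0$, let $\mathcal E(w)$ be the minimum of $\sum w_i\int|\nabla u_i|^2$ over nonnegative $H^1$ functions with $u_i=1$ on $E_i$ and $u_iu_j=0$ for $i\ne j$. A minimizer defines an energy-minimizing map $(\sqrt{w_i}\,u_i)$ from $\Sigma$ to a star-shaped tree.

We use the following standard facts about this map [GS, KS, Wo]. It is unique, locally Lipschitz, and continuous up to the boundary. Its Hopf differential $q=\sum w_i(\partial_zu_i)^2dz^2$ is holomorphic. By minimality, $u_i$ is harmonic where it is positive in $\Sigma$, and $\{u_i>0\}$ is connected.

Choose $c_i$ with $\operatorname{cap}(E_i,\Omega_i)<c_i<2\pi/\tau_i$. Since $\mathcal E(w)\le\sum w_i\operatorname{cap}(E_i,\Omega_i)$, the concave function
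$$\mathcal E(w)-\sum c_iw_i+\sum\log w_i$$
attains its maximum at some $w$. Let $u$ be the minimizer for $w$, and $u^\epsilon$ the minimizer for $w+\epsilon e_i$. Then
$$\epsilon\int|\nabla u_i^\epsilon|^2\le\mathcal E(w+\epsilon e_i)-\mathcal E(w)\le\epsilon c_i .$$
By uniqueness $u^\epsilon\rightharpoonup u$ as $\epsilon\downarrow0$, so $\int|\nabla u_i|^2\le c_i$. The functions $t_i=2\pi u_i/\int|\nabla u_i|^2$ satisfy (a).

By Hopf's lemma, $q$ has no zeros on $\partial\Sigma$. Away from its zeros, in a natural coordinate $\zeta=2\int\sqrt q$, we have $\sqrt{w_i}\,u_i=\pm\operatorname{Re}\zeta+\text{const}$ wherever $u_i>0$. Thus along a horizontal trajectory, the bounded function $\sum\sqrt{w_i}\,u_i$ is the absolute value of a nonconstant affine function of length. Every trajectory therefore has finite length and ends at zeros or on $\partial\Sigma$. Removing the finitely many trajectories that end at zeros leaves rectangles. This proves (b).

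The orders $m$ of the zeros sum to $-2\chi(\Sigma)=2k-2$. A zero of order $m$ has $m+2$ sectors, and each of the two horizontal sides of a strip uses at least one sector. A critical point of $t_i$ is a multiple zero. Hence
$$2N\le\sum(m+2)\le(2k-2)+2(2k-2-k'),$$
which gives (c).

If a hole met no other cell, making $u_i$ constant on it would lower the energy. Cells are connected and $\infty\in C_0$, so (d) follows. ∎

### 2.2. Flux coordinates

Fix a cell and drop its index. Label gradient lines by the flux coordinate $s\in\mathbb R/2\pi\mathbb Z$ on $\partial E$. Let $F(t,s)\in\mathbb C$ be the point at level $t$ on the line $s$, with $s$ oriented so that $F_t=iF_s$. The strips divide the $s$-circle into $n$ *arcs*, whose half-lengths $b$ sum to $\pi$.

Norms, inner products and Fourier coefficients refer to $ds/2\pi$. Put $\mathsf D=-i\partial_s$ and $G=-ie^tF_s$. Over each arc,
$$G_t=(1-\mathsf D)G.\tag{2}$$
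For a round cell of radius $R$, one has $G=R\omega e^{is}$ with $|\omega|=1$.

In the rest of this subsection the cell is not $C_0$. Let $U_t$ be the region above level $t$, and put $a(t)=e^{2t}|U_t|/\pi$.

At a regular level, $F(t,\cdot)$ traverses $\partial U_t$, possibly jumping between boundary curves at the ends of arcs. Gradient lines do not cross. So each boundary curve is traversed in its cyclic order, and the parameter sets of different curves do not interlace. Consequently $s\mapsto\int^sF_s$ is a closed curve obtained by splicing together translates of the boundary curves, and its signed area is $|U_t|$. Thus
$$G_0=0,\qquad a=\sum_{m\ne0}\frac{|G_m|^2}m,\qquad -\frac{a'}2=\|G\|^2-a=\sum_{m\ne0}\frac{m-1}m|G_m|^2=:W\ge0 .$$
Comparing coefficients gives
$$-W/2\le a-|G_1|^2\le W.\tag{3}$$
Set
$$R^2=a(\tau)\ge V>\tfrac13,\qquad \mathcal D=a(0)-R^2=2\int_0^\tau W\,dt.$$
In particular $|C|/\pi=a(0)>1/3$.

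Let $t_*$ be the largest critical value in $C\setminus E$, or $0$ if there is none. For $t>t_*$, equation (2) holds on the whole circle. Hence $G_1=R_1\omega$ is constant there, with $R_1\ge0$ and $|\omega|=1$. For $C_0$ we put $\omega=1$.

At regular levels $t<\min(t_*,\tau)$, the domain $U_t$ has a hole. By Lemma 5(d), this hole has area at least $\pi/3$. The isoperimetric inequality, applied to the outer boundary and to the hole, gives $\|G\|\ge\sqrt{a+1/3}+\sqrt{1/3}$. Hence $W\ge\frac2{\sqrt3}\|G\|$. Using $a\ge1/3$ and $|G_1|^2\le\|G\|^2-W/2$, we obtain
$$W\ge\tfrac23(1+\sqrt2),\qquad |G_1|\le\tfrac{\sqrt3}2\big(W-\tfrac13\big)\qquad\text{for }t<\min(t_*,\tau).\tag{4}$$

### 2.3. The edge terms

Write $[f]=\frac12\int_{-1}^1f\,dx$, and put
$$\xi_1=\tfrac45(x-x^5),\qquad \xi_0=\tfrac58(1-x^2)(1-3x^2),$$
$$g_1(b)=[\xi_1\sin bx],\qquad g_0(b)=[\xi_0\cos bx].$$
Call an arc *short* if $b<1/6$, and *long* otherwise.

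Consider a strip with sides $i,j$, where $b_i\ge b_j$. By Lemma 5(b), its two arcs have a common parameter $x\in[-1,1]$, with $s=s_i+b_ix$ on one side and $s=s_j-b_jx$ on the other. Put $\nu_i=\omega_ie^{is_i}$ and $\nu_j=\omega_je^{is_j}$. Choose real $\alpha,\beta$ with $\nu_i=ie^{i(\alpha+\beta)}$, subject to:

- $e^{2i\alpha}=\nu_i\nu_j$ if both arcs are long;
- $\beta=0$ otherwise.

Let $\xi=\xi_1\cos\beta+\xi_0\sin\beta$. Over each of the two arcs define
$$X(t,s)=\sigma\,(1-t/T)_+\,e^{i\alpha}\xi(x).$$
In a full cell, $T=\sigma$ on long arcs and $T=\frac52b\sigma$ on short arcs. In a thin cell, $T$ is the minimum of this number and $\tau$.

At $t=0$, define
$$\mathcal H=\operatorname{Re}\langle G,X\rangle=\operatorname{Re}\frac1{2\pi i}\int\overline X\,dF .$$
Neighbouring cells use the same boundary values of $X$ and opposite orientations. Therefore
$$\sum_{i=0}^k\mathcal H_i=0.\tag{5}$$
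Since $X$ vanishes at the ends of arcs, (2) gives
$$\mathcal H=\int_0^\tau\operatorname{Re}\langle G,Y\rangle\,dt,\qquad Y=\zeta+(\mathsf D-1)X,\qquad\zeta=-X_t.\tag{6}$$

On each arc, let $\zeta^{\rm odd}$ be the part of $\zeta$ that is odd in $x$. Let $Z$ solve $\mathsf DZ=\theta\zeta^{\rm odd}$ and vanish at both ends, where $\theta=0.9$ for $b\le1.8$ and $\theta=0$ for $b>1.8$. Put $r=\zeta-(\mathsf D-1)Z$ and
$$\mathcal C=\frac12\int_0^\tau\big(\|\zeta\|^2+2\|r\|^2+\|X_s\|^2\big)\,dt .$$

**Lemma 6.** *For a cell other than $C_0$ and any $\eta>0$,*
$$\frac{\mathcal D}\eta-2\mathcal H\ge-\eta\,\mathcal C+\int_0^\tau\Big(\frac{3\eta}2|\zeta_1|^2+\frac\eta2|Z_1|^2-2\operatorname{Re}G_1\overline{\zeta_1}\Big)dt.\tag{7}$$

*Proof.* For $m\ne0,1$, completing the square gives
$$\frac2\eta\frac{m-1}m|G_m|^2-2\operatorname{Re}G_m\overline{Y_m}\ge-\frac\eta2\frac m{m-1}|Y_m|^2 .$$
Also $Y_1=\zeta_1$, and for $m\neq1$,
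$$\frac m{m-1}|Y_m|^2=|\zeta_m|^2+\frac{|\zeta_m|^2}{m-1}-m\frac d{dt}|X_m|^2+m(m-1)|X_m|^2,$$
$$\frac{|\zeta_m|^2}{m-1}=(m-1)|Z_m|^2+2\operatorname{Re}\overline{Z_m}r_m+\frac{|r_m|^2}{m-1}\le m|Z_m|^2+2|r_m|^2 .$$
On each arc, $X$ and $Z$ are constant multiples of real functions vanishing at the ends. Hence $\sum m|X_m|^2=\sum m|Z_m|^2=0$. Summing over $m\ne1$ and using $r_1=\zeta_1$, we get
$$\sum_{m\ne1}\frac m{m-1}|Y_m|^2\le\|\zeta\|^2+2\|r\|^2+\|X_s\|^2-3|\zeta_1|^2-|Z_1|^2+\frac d{dt}|X_1|^2.$$
The last term has nonpositive integral. ∎

We now compute the contribution of each arc. Write
$$-\operatorname{Re}\,\omega\int_0^\tau\overline{\zeta_1}\,dt=\sigma\sum\frac b\pi\,g,\qquad -\operatorname{Re}\,\omega\int_0^\tau\overline{Z_1}\,dt=\sigma\sum\frac b\pi\,\tilde g .$$
On a long arc, the choice of $\alpha,\beta$ and the identity $Z_1=(\mathsf DZ)_1$ give
$$g=[\xi\sin(bx+\beta)]=g_1(b)\cos^2\beta+g_0(b)\sin^2\beta,\qquad \tilde g=\theta g_1(b)\cos^2\beta .$$
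On a short arc, $|g|\le g_1(b)$ and $\tilde g=0.9g$.

Let $\Xi=\int_{-1}^x\xi_1$. Then
$$[\xi_1^2]=\tfrac{512}{5775},\quad[\xi_1'^2]=\tfrac{256}{225},\quad[\Xi^2]<0.0317,\quad[\xi_0^2]=\tfrac5{42},\quad[\xi_0'^2]=\tfrac{115}{84}.$$
Cross terms in $\mathcal C$ vanish, by parity and because $e^{-i\alpha}Z$ is imaginary. Since $\sigma\le1/5$, a full cell satisfies $\mathcal C\le\sigma\sum\frac b\pi c$. Here $c=0.0374/b$ on short arcs, and $c=c_1\cos^2\beta+c_0\sin^2\beta$ on long arcs, with
$$c_0=\frac5{28}+\frac{0.009127}{b^2},\qquad c_1=\frac{0.007586}{b^2}+\begin{cases}0.04522+0.02572\,b^2,&b\le1.8,\\0.133,&b>1.8.\end{cases}$$
In a thin cell, shortening $T$ adds at most $\frac5{28}\sigma(\sigma/\tau-1)$ to this bound.

**Lemma 7.** *Let $I=0.105$ and $f=2.24g+0.07\tilde g-c+I/b$. On every arc,*
$$f\ge0.2995,\qquad f-c/3\ge0.24,\qquad |g|,|\tilde g|\le0.233 .$$
*In a full cell, $|\zeta_1(t)|\le0.233$ for all $t$.*

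These one-variable estimates are proved in the Appendix.

### 2.4. The inequality for one cell

Put $h=1$ if $t_*>0$, and $h=0$ otherwise.

**Proposition 8.** *Every cell other than $C_0$ satisfies*
$$a(0)\ge(\text{its value})+\frac{15}{16}\Big(2\mathcal H-\frac{\sigma I}\pi(n+2h-6)\Big).$$

*Proof for full cells.* A bar denotes the average over $0<t<\sigma$. Put
$$\mathcal T=\frac1\sigma\Big(\frac{16}{15}\mathcal D-2\mathcal H\Big)+\frac I\pi(n+2h)+0.00245,\qquad \varepsilon=|R-1|,\qquad\delta=|R-R_1| .$$
We will show that
$$\mathcal T\ge0.2995-\tfrac23(1.12-R)^2-2\varepsilon^2.\tag{8}$$
This suffices. Subtracting $0.00245+6I/\pi$ from the right side leaves at least $0.0869+0.16(R-1)-\frac83(R-1)^2$. Multiplying by $\frac{15}{16}\sigma$ gives at least $\phi_\sigma(R^2)-R^2$, and $R^2\ge V$.

Let $\mathcal G=\sum\frac b\pi g$ and $\tilde{\mathcal G}=\sum\frac b\pi\tilde g$. By Cauchy–Schwarz, $\overline{|\zeta_1|^2}\ge\mathcal G^2$ and $\overline{|Z_1|^2}\ge\tilde{\mathcal G}^2$. For any real $\rho$,
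$$\tfrac32\mathcal G^2+2\rho\mathcal G\ge2.24\,\mathcal G-\tfrac23(1.12-\rho)^2,\qquad \tfrac12\tilde{\mathcal G}^2\ge0.07\tilde{\mathcal G}-0.00245 .$$
Insert these bounds in (7) and use Lemma 7. If $h=0$, the choice $\eta=1$, $\rho=R_1$ gives
$$\mathcal T\ge0.2995-\tfrac23(1.12-R_1)^2+\tfrac2{15}\overline W.\tag{9}$$
In all cases, the choice $\eta=4/3$, $\rho=R$ gives
$$\mathcal T\ge0.24+0.066h-\tfrac23(1.12-R)^2-2\varepsilon^2+\overline M,\tag{10}$$
where
$$M(t)=0.63W-0.466|G_1-R\omega|+2\varepsilon^2 .$$

For $t<t_*$, use (4) and $0.466R-2\varepsilon^2\le0.4932$. They give
$$M\ge0.2264\,W+0.1345-0.4932>0 .$$

Suppose $t_*<\sigma$, and let $W_*$ be the average of $W$ over $(t_*,\sigma)$. On this interval, (3) gives
$$R^2-R_1^2\le W(t),\qquad R_1^2-R^2\le\tfrac12W(t)+2\sigma W_*.$$
Hence
$$W_*\ge\delta(R+R_1)\ge\delta\max(2-2\varepsilon-\delta,\ \delta).$$
After minimizing over $\varepsilon$, the average of $M$ on $(t_*,\sigma)$ is therefore at least
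$$\max\big(0.794\delta-0.829\delta^2,\ \ 0.63\delta^2-0.466\delta\big).$$
This is always nonnegative. It is at least $0.06$ for $\delta\ge0.09$: use the first expression up to $\delta=0.86$ and the second beyond.

So (10) implies (8) if $h=1$, and also if $h=0$ and $\delta\ge0.09$. In the remaining case, the right side of (9) exceeds that of (8) by at least
$$\tfrac2{15}\delta(2-2\varepsilon-\delta)-\tfrac43(0.12+\varepsilon)\delta-\tfrac23\delta^2+2\varepsilon^2\ \ge\ 0.106\,\delta-1.12\,\delta^2\ \ge\ 0 .$$

*Proof for thin cells.* Lemma 7 gives $\frac43c\le I/b+0.2983$. Hence
$$\tfrac43\mathcal C\le\frac{\sigma I}\pi n+0.061\sigma+0.239\frac{\sigma^2}\tau.\tag{11}$$
Take $\eta=4/3$ in (7). By (3), the integral there is at least
$$-\tfrac12\int_0^\tau|G_1|^2dt\ge-\tfrac\tau2(R^2+\mathcal D)-\tfrac18\mathcal D\ge-\tfrac\tau2R^2-\tfrac14\mathcal D .$$
Thus
$$\tfrac{16}{15}\mathcal D-2\mathcal H\ge-\frac{\sigma I}\pi(n-6)-0.262\sigma-0.239\frac{\sigma^2}\tau-\frac\tau2R^2,$$
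which implies the claim. ∎

*Proof of Theorem 4.* For the outer cell,
$$a_0:=\frac{|C_0\setminus E_0|}\pi\ge2\int_0^{\tau_0}e^{-2t}\|G\|^2dt\ge\frac32\int_0^{\tau_0}\|G\|^2dt .$$
Also $|Y|^2=|\zeta-X|^2+|X_s|^2\le|\zeta|^2+|X_s|^2$. By (6) and (11),
$$\tfrac{16}{15}a_0-2\mathcal H_0\ge-\tfrac43\mathcal C\ge-\frac{\sigma I}{\pi} n_0-C(\tau_0).$$
Multiply by $15/16$ and add the inequalities of Proposition 8. The $\mathcal H_i$ cancel by (5). By Lemma 5(c), $\sum_{i\ge0} n_i+2\sum_{i\ge1} h_i\le6k$. The sets $C_0\setminus E_0,C_1,\dots,C_k$ are disjoint subsets of $Q'$. So the values sum to at most $|Q'|/\pi+C(\tau_0)$, as required. ∎

## 3. From eigenvalues to condensers

Let $\Omega$ be a smooth bounded domain with first eigenfunction $u>0$ and eigenvalue $\lambda=\Lambda\mu$. The function $u$ is analytic and has no critical points near $\partial\Omega$, so it has finitely many critical values.

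Starting from $\Omega$, follow a nested family of components $E$ of $\{u>t\}$ as $t$ increases. At a critical value, continue with a component on which the mean of $u$ is largest. Reparametrize by $y$, starting at $0$, and define
$$dy=\frac{2\pi\,dt}{\lambda\int_Eu},\qquad V(y)=\frac{e^{2y}|E|}\pi,\qquad v=\mu V,\qquad\gamma=\frac{t|E|}{\int_Eu}.$$
If the family ends at a finite $y$, then $\gamma\to1$ there, and we set $V=0$ afterwards.

The flux of $u$ through $\partial E$ is $\lambda\int_Eu$. Use the parameter $y$ as a test function, extended by constants to the discarded components. This shows that $(E(y),\Omega)$ has modulus at least $y$.

The isoperimetric and Cauchy–Schwarz inequalities give $d\log|E|/dy\le-2$, so $V$ is nonincreasing. Between critical values,
$$d\gamma=\frac{\lambda|E|}{2\pi}dy+\gamma(1-\gamma)\,d\log|E| .$$
At critical values $\gamma$ can only jump down. With $\kappa(y)=\frac\Lambda2e^{-2y}$, we obtain
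$$\gamma'\le\kappa v-2\gamma(1-\gamma),\qquad\gamma(0)=0.\tag{12}$$

We also need a comparison of Talenti–Chiti type. Let
$$B(\rho)=\frac{\sqrt\rho\,J_0(\sqrt\rho)}{2J_1(\sqrt\rho)}=1-\sum_m\frac\rho{j_{1,m}^2-\rho}.$$
This function is decreasing and concave on $[0,\Lambda]$. If $\rho=\lambda|E|/\pi=\Lambda e^{-2y}v$ is less than $\Lambda$, then
$$\gamma\ge B(\rho).\tag{13}$$
Indeed, $w=u-t$ satisfies $\lambda t\int_Ew=\int_E(2\lambda tw+\lambda w^2-|\nabla w|^2)$. By symmetrization, this is at most the maximum of the same functional on the disk of area $|E|$. That maximum is attained at $t\big(J_0(\sqrt\lambda|x|)/J_0(\sqrt\rho)-1\big)$, which gives (13).

Now assign to $\Omega$ a value $\varphi(\sigma)$ for each $\sigma\in[0,\frac15]$. For $\sigma>0$, it is either the value of a condenser in $\Omega$ admissible in Theorem 4, or $0$ if we use no condenser. Put $\varphi(0)=V(0)=|\Omega|/\pi$.

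Let $K=\int_0^{1/5}\kappa=0.4766\ldots$, and define the probability measure
$$dm=0.02\,\delta_0+0.48\,\frac{\kappa(\sigma)\,d\sigma}K+0.5\,\delta_{1/5}\qquad\text{on }[0,\tfrac15].$$
The mean of $\kappa\,d\sigma/K$ is $0.09335\ldots$, so the mean of $m$ is $\bar\sigma=0.1448\ldots$.

**Proposition 9.** *The condensers can be chosen so that $\mu+\int\varphi\,dm\ge2.0117$.*

*Proof.* Put $z=2.012-\mu$.

**Step 1: two easy cases.** If $0.02V(0)\ge z$, use no condensers.

Next suppose that some $y\in(0,\frac15]$ satisfies
$$V(y)>\tfrac13,\qquad (1-y/2)V(y)-0.05-0.009/y\ge z.$$
For each $\sigma$, use the thin condenser $(E(\tau),\Omega)$ with $\tau=\min(\sigma,y)$. Then $\varphi\ge z$ everywhere.

We may therefore assume that $z>0$, that $V\le50z$, and that
$$V(y)\le\frac{\max(\frac13,z+0.05)+0.009/y}{1-y/2}\qquad(0<y\le\tfrac15).\tag{14}$$

**Step 2: a priori bounds.** Use $V\le50z$ for $y\le0.0004$ and (14) beyond that. Since $\kappa/(1-y/2)\le2.892e^{-1.47y}$,
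$$\int_0^{1/5}\kappa V\le0.502\max(\tfrac13,z+0.05)+0.058z+0.162 .$$
Let $A=\int_0^{1/5}\kappa v$. If $z+0.05\ge\frac13$, then $A\le\mu(1.314-0.56\mu)$. Otherwise $A\le\mu(0.3294+0.058z)\le0.663$. In both cases
$$A\le0.771,\qquad A\le1.086-0.21\mu,\qquad A\le1.314\mu.\tag{15}$$
By (12), $\gamma\le0.771$. So the family of components continues past $y=1/5$.

**Step 3: a loss at depth $1/5$ forces an excess before it.** Define
$$L=\big(1-v(\tfrac15)\big)_+,\qquad P=\frac1K\int_0^{1/5}\kappa(v-1)_+,\qquad N=\frac1K\int_0^{1/5}\kappa(1-v)_+ .$$
Monotonicity gives $N\le L$. We claim that
$$v(\tfrac15)\ge\tfrac12,\qquad V(\tfrac15)>\tfrac13,\qquad1.03P\ge1.357L+N.\tag{16}$$
This is clear if $L=0$, so suppose $L>0$.

The disk solution $\gamma_*(y)=B(\Lambda e^{-2y})$ satisfies (12) with equality and $v=1$. The difference $\Delta=\gamma-\gamma_*$ therefore satisfies
$$\Delta'\le\kappa(v-1)+2(\gamma+\gamma_*-1)\Delta .$$
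By (13), $\Delta(\frac15)>0$. We use the values
$$B(\Lambda e^{-2/5})=0.4115\ldots,\qquad B(\tfrac12\Lambda e^{-2/5})=0.7354\ldots.$$
Since $\gamma\le0.771$ and $\gamma_*'\ge1.43$,
$$\int_0^{1/5}2(\gamma+\gamma_*-1)_+\le\frac{(0.412-0.229)^2}{1.43}<\log1.03 .$$

Apply Gronwall's lemma on the last interval on which $\Delta>0$. Then $v>1$ somewhere on that interval, and hence everywhere before it. The resulting integral may therefore be extended to $0$, which gives
$$\Delta(\tfrac15)\le K(1.03P-N)\le1.03A-K.\tag{17}$$
The right side is less than $0.32$, so (13) forces $v(\frac15)\ge\frac12$. Concavity of $B$ then gives $\Delta(\frac15)\ge0.647L$. With (17), this proves the third inequality in (16). With (15) and (17), it gives $0.647L\le0.642-0.2163\mu$. Thus $v(\frac15)>\mu/3$, and (16) is proved.

In particular $P\ge N$. So $A\ge K$, and (15) gives $\mu\ge0.36$.

**Step 4: averaging.** By (16), we may use the full condenser $(E(\sigma),\Omega)$ for every $\sigma$. Then
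$$\mu\varphi(\sigma)=v+\sigma\big[0.0814\mu+0.075(v-\mu)-2.575(\sqrt v-\sqrt\mu)^2\big].$$
We use three bounds:

- Always, $(\sqrt v-\sqrt\mu)^2\le\frac43(\sqrt v-1)^2+4(\sqrt\mu-1)^2$.
- If $\frac12\le v\le1$, then $(\sqrt v-1)^2\le0.1716(1-v)$.
- If $v\ge1$, then (14) gives $v\le1.182+0.0202/\sigma$. Hence $\sigma(\sqrt v-1)^2\le\sigma(v-1)^2/4\le0.0142(v-1)$.

They yield
$$\mu\varphi(\sigma)\ge1+\sigma\big[0.0814\mu+0.075(1-\mu)-10.3(\sqrt\mu-1)^2\big]+\ell(\sigma),$$
where $\ell(0)=v(0)-1\ge P$ and, for $\sigma>0$,
$$\ell(\sigma)=0.95(v-1)_+-(1+\tfrac23\sigma)(1-v)_+ .$$
By (16),
$$\int\ell\,dm\ge0.476P-0.48N-0.597L\ge0.03L-0.018N\ge0 .$$
Since $\mu\ge0.36$, we have $(\sqrt\mu-1)^2\le(\mu-1)^2/2.56$. Therefore
$$\mu+\int\varphi\,dm\ge2+0.0814\bar\sigma+\frac{0.41(\mu-1)^2-0.011(\mu-1)_+}\mu\ge2.01178-0.00008 .\qquad∎$$

*Proof of Theorem 1.* By inner approximation, assume that the $\Omega_i$ are smooth and connected. For every $\sigma$, Theorem 4 gives $\sum_i\varphi_i(\sigma)\le|Q|/\pi$; for $\sigma=0$ this is trivial. Integrating against $m$ and applying Proposition 9, we get
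$$\frac1\Lambda\sum\lambda(\Omega_i)+\frac{|Q|}\pi\ge2.0117\,k .$$
Dilate the configuration so that the two terms on the left are equal. Then
$$|Q|\sum\lambda(\Omega_i)\ge\pi\Lambda\,(1.00585)^2k^2>18.38\,k^2.\qquad∎$$

## 4. Proof of Theorem 3

We combine the Voronoi method of Fejes Tóth [FT] with reduced moduli of triangles, as used by Solynin for polygons [So]. The point is that a Voronoi edge is a mirror for its two adjacent triangles.

By inner approximation, assume that the domains are smooth. Let $p$ run over the $p_i$ and their lattice translates. Let $g_p$ be the corresponding Green functions, extended by zero, and $r_p$ the harmonic radii. Put $\hat g_p=g_p-\sum_{p'\ne p}g_{p'}$. Then
$$\hat g_p+\hat g_{p'}\le0\qquad(p\ne p').\tag{18}$$

Cut the Voronoi cell of $p$ into triangles $T$ with apex $p$, one on each edge. Write $2\pi s_T$ for the apex angle. In one period $\sum s_T=k$, and Euler's formula gives at most $6k$ triangles.

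Let $g_T$ be harmonic in $T$, zero on the base and Neumann on the other two sides, with $g_T=\log(R_T/|x-p|)+o(1)$ at $p$. Remove a disk of radius $\epsilon$ about $p$. The inequality $|\nabla\hat g_p|^2\ge2\nabla\hat g_p\cdot\nabla g_T-|\nabla g_T|^2$ and Green's formula give
$$\int_{T\setminus B_\epsilon(p)}|\nabla\hat g_p|^2\ge2\pi s_T\Big(2\log\frac{r_p}\epsilon-\log\frac{R_T}\epsilon\Big)-2\int_{\rm base}\hat g_p\,|\nabla g_T|+o(1).$$
Sum over one period. The left sides add up to $2\pi\sum_i\log(r_{p_i}/\epsilon)+o(1)$. The two triangles on a Voronoi edge are mirror images, so they have the same $|\nabla g_T|$ on it. By (18), the base terms have a nonnegative total. Hence
$$\sum_i\log r_{p_i}\le\sum_Ts_T\log R_T.\tag{19}$$

Let $T$ have angles $2\pi s,\pi\alpha,\pi\beta$. Up to similarity, it is the image of the upper half-plane under $\int_0^\zeta w^{2s-1}(1-w)^{\alpha-1}dw$. In this normalization,
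$$R_T=\frac{4^{2s}}{2s},\qquad|T|=\frac\pi2\,\frac{\Gamma(2s)\Gamma(\alpha)\Gamma(\beta)}{\Gamma(1-2s)\Gamma(1-\alpha)\Gamma(1-\beta)} .$$
The derivative of $\log(\Gamma(x)/\Gamma(1-x))$ is concave and symmetric about $\frac12$. Since $\alpha+\beta<1$, the area for fixed $s$ is therefore least when $\alpha=\beta$. The duplication formula gives
$$|T|\ge\pi s\,\mathcal Z(s)R_T^2,\qquad\mathcal Z(s)=\frac{\Gamma(1+s)^2\,\Gamma(1-2s)}{\Gamma(1-s)^2\,\Gamma(1+2s)} .$$
As also used in [Li, Wa],
$$\log\mathcal Z(s)=\sum_{m\ge3\text{ odd}}\frac{2^{m+1}-4}m\,\zeta(m)s^m ,$$
so $\log\mathcal Z$ is increasing and convex on $(0,\frac12)$.

By Cauchy–Schwarz, $\sum s_T^2/k\ge1/6$. Apply Jensen's inequality twice, with weights $s_T/k$. Then (19) gives
$$\frac2k\sum_i\log r_{p_i}\le\sum_T\frac{s_T}k\log\frac{|T|}{\pi s_T\mathcal Z(s_T)}\le\log\frac A{\pi k\,\mathcal Z(1/6)} .$$
For the honeycomb, the functions $g_T$ are restrictions of the Green functions and every step is an equality. In particular $r(H,0)^2=1/(\pi\mathcal Z(1/6))$. ∎

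## Appendix. Proof of Lemma 7

**Bounds on $g_0$ and $g_1$.** On $[0,\pi]$ the function $g_1$ is nonnegative and concave, and
$$\tfrac{16}{105}b-\tfrac8{675}b^3\le g_1(b)\le\tfrac{16}{105}b .$$
Since $[\sin^2bx]\le0.61$, Cauchy–Schwarz gives $g_1\le0.233$.

The Taylor series
$$\tfrac85g_0(b)=\frac4{15}+\frac{2b^2}{105}-\frac{b^4}{630}+\frac{b^6}{24948}-\frac{b^8}{1853280}+\cdots$$
has an alternating, decreasing tail on $[0,\pi]$. It gives $g_0\le0.215$ and
$$\tfrac85g_0(b)\ge p(b):=\frac4{15}+\frac{2b^2}{105}-\frac{b^4}{630}+\frac{b^6}{30000}.$$

The bounds on $g$ and $\tilde g$ follow. In a full cell, a long arc contributes at most $\frac b\pi\max(g_0,g_1)$ to $|\zeta_1|$. A short arc contributes at most $\frac b\pi\cdot\frac{2g_1}{5b}\le0.061\frac b\pi$. Hence $|\zeta_1|\le0.233$.

**Short arcs.** Here $2.24g+0.07\tilde g\ge-0.059$ and $1/b\ge6$. So $f\ge0.34$ and $f-c/3\ge0.27$.

On long arcs, $f$ and $c$ are affine in $\cos^2\beta$. It suffices to treat $\beta=0$ and $\beta=\pi/2$.

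**The case $\beta=0$.** For $b\le1.8$,
$$f\ge f_1(b):=0.3509b-0.0273b^3-0.02572b^2-0.04522+\frac{0.105}b-\frac{0.007586}{b^2}.$$

- On $[\frac16,\frac14]$, the terms with negative powers of $b$ are concave in $1/b$, both for $f$ and for $f-c/3$. Their endpoint values give $f\ge0.309$ and $f-c/3\ge0.25$.
- On $[\frac14,0.9]$, the function $b^3f_1''$ is concave and positive at both ends, so $f_1$ is convex. Also $f_1(0.5)>0.3$ and $f_1'(0.49)<0<f_1'(0.5)<0.007$. Hence $f_1\ge0.2999$.
- On $[0.9,1.8]$, replace $1/b$ by its lower bound $2-b$ in the term $0.105/b$. The result is concave and exceeds $0.33$ at both ends.
- On $(1.8,\pi]$, we have $g_1\ge0.2$ by concavity, since $g_1(1.8)>0.2$ and $g_1(\pi)=16/\pi^3-96/\pi^5>0.2$. Also $c\le0.136$. Hence $f\ge0.31$.

For $b\ge\frac14$ we have $c\le0.169$, so $f-c/3\ge0.24$ follows.

**The case $\beta=\pi/2$.** Put $q(b)=0.105/b-0.01217/b^2$. Then
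$$f-c/3\ge1.4\,p(b)+q(b)-\tfrac5{21}.$$
On $[\frac16,0.8]$ we have $p\ge\frac4{15}$ and $q\ge0.112$, so $1.4p+q>0.485$.

On $[0.8,\pi]$, the function $q$ is decreasing and $p$ is concave in $b^2$. On each interval below, $p$ is least at the left end and $q$ at the right end.

| interval | lower bound for $1.4p+q$ |
|---|---|
| $[0.8,\,1]$ | 0.4823 |
| $[1,\,1.15]$ | 0.4799 |
| $[1.15,\,1.3]$ | 0.4783 |
| $[1.3,\,1.45]$ | 0.4788 |
| $[1.45,\,1.65]$ | 0.4791 |
| $[1.65,\,2]$ | 0.4798 |
| $[2,\,\pi]$ | 0.4796 |

All entries exceed $0.24+\frac5{21}$, so $f-c/3\ge0.24$. Since $c\ge\frac5{28}$, we also get $f\ge0.2995$. ∎
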